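\documentclass[aps,prl,onecolumn,letterpaper]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\Ra}{\mathrm{Ra}}

\begin{document}
\title{Convective Inverse Energy Transfer in the Vortex Gas of a Trapped Two-Dimensional Superfluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantized vortex costs more energy where the superfluid is denser. Here we prove that this can make a neutral, uncorrelated vortex gas in a circular or annular trap unstable to convection. Above a sharp threshold, an arbitrarily small generic irregularity of the stirring sends a fixed fraction of the energy from below the intervortex spacing to the scale of the trap, with probability tending to one as the vortex number $N$ grows. Clusters of net charge proportional to $N$ form without any annihilation. The time-integrated energy flux is negative and independent of wavenumber over arbitrarily many decades. The proof concerns Hamiltonian vortex dynamics with the unregularized interaction. For weak inhomogeneity, the flow and the clusters carry over to the Gross-Pitaevskii equation.
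\end{abstract}
\maketitle

Two-dimensional flows tend to organize themselves: energy supplied in small eddies reappears as motion on the scale of the container \cite{Kraichnan}. In a superfluid the smallest eddies are quantized vortices, and it is harder to say when this happens. Neely \emph{et al.}\ \cite{Neely} stirred a trapped Bose-Einstein condensate (BEC) and reported large-scale flow, together with numerical evidence for small vortex clusters and one decade of $k^{-5/3}$ spectrum. They left the energy flux of an inhomogeneous BEC as an open problem. Here we determine this flux for a gas of many vortices. Our main result is a theorem about randomly placed vortices and antivortices. Above a sharp threshold, (i) a fixed fraction of the energy passes from microscopic scales to the scale of the trap, (ii) macroscopic clusters form at exactly constant vortex number, and (iii) the same energy crosses every wavenumber of an arbitrarily wide range, toward large scales. No ergodic hypothesis is used.

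Onsager explained large vortex clusters as equilibrium states of negative temperature \cite{Onsager}. Simulations of uniform superfluids have since reached such states through forcing, energetic initial data, or the heating that accompanies vortex annihilation \cite{Numerics,Simula}, and experiments have observed them in box traps \cite{Experiments}; see Ref.~\cite{Review} for a review. Inhomogeneity has appeared to be an obstacle, since clusters that emerge in uniform traps were not found in harmonic ones \cite{Groszek}. We show that it can instead supply their energy.

We consider a disc or annulus $D$ with hard walls and outer radius 1. The atomic density $\rho(r)$ is smooth and positive up to the walls, and $dm=\rho\,d^2x$. Let $G(x,x')$ be the Green function of $-\nabla\cdot(\rho^{-1}\nabla)$. It vanishes on the outer wall and is constant, with zero circulation, on the inner wall. For vortices at $x_i$ with signs $\kappa_i=\pm1$ we adopt the usual vortex model of an inhomogeneous fluid \cite{Model},
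\begin{equation}\label{H}
H=\sum_i\Big[V(x_i)+\frac{R(x_i)}{N}\Big]+\frac1N\sum_{i<j}\kappa_i\kappa_jG(x_i,x_j),
\qquad \kappa_i\rho(x_i)\,\dot x_i=\nabla_i^\perp H .
\end{equation}
Here $\nabla^\perp=(\partial_2,-\partial_1)$, and the energy unit is $Nh^2/M$ times the unit of density, for atomic mass $M$. The self-energy of a vortex is $V=\Lambda\rho/(4\pi N)$, where $\Lambda=\ln(1/\xi)$ and $\xi$ is the healing length. The term $R$ contains the image energy and other corrections of order one.

We let $N\to\infty$ at fixed $\Lambda/N$, so that $V$ is fixed. The proofs require only that $V$ and $R$ be smooth and radial, that $|\nabla R|\le C/d$ at distance $d$ from the walls, and that the precession rate $\Omega=-V'/(r\rho)$ be smooth and positive on $\overline D$. A harmonic trap with a hard central barrier and an outer wall inside the Thomas-Fermi radius has such a $V$.

To resolve the energy by scale we use the modes $-\nabla\cdot(\rho^{-1}\nabla e_l)=k_l^2\rho^{-1}e_l$, with the wall conditions of $G$ and $\int\rho^{-1}|\nabla e_l|^2d^2x=1$. The fields $\rho^{-1/2}\nabla^\perp e_l$ form an orthonormal basis for the density-weighted vortex velocity, and $k_l$ is the local wavenumber. The energy per vortex below wavenumber $k$, and the flux through $k$, are
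\begin{equation}
E_N(k,t)=\frac12\sum_{k_l\le k}\Big[\frac1N\sum_i\kappa_ie_l(x_i(t))\Big]^2,
\qquad \Pi(k,t)=-\partial_tE_N(k,t).
\end{equation}

We represent small-scale stirring by giving the vortices independent fair signs and independent positions with law $n_0\,dm$, where
\begin{equation}
n_0=n_*+\delta g,\qquad n_*=F(V)>0,\qquad w\equiv F'(V)>0 .
\end{equation}
The smooth profile $n_*$ is axisymmetric and has more vortices per atom where the BEC is denser. The seed $g$ describes an irregularity of the stirring. It is smooth, has zero mean, vanishes on the walls, and obeys $|g|\le1$. It does not distinguish the two signs, so the mean vorticity is initially zero everywhere.

At large $N$ the two species turn out to have densities $f_\pm$, relative to $dm$, that obey
\begin{equation}\label{pde}
\partial_tf_\pm+(u\pm b)\cdot\nabla f_\pm=0,\qquad
u=\rho^{-1}\nabla^\perp G\omega,\qquad b=\rho^{-1}\nabla^\perp V,\qquad f_\pm(0)=\tfrac12n_0 .
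\end{equation}
Here $\omega=f_+-f_-$ and $G\omega=\int G(\cdot,x')\omega(x')\,dm(x')$. We write $n=f_++f_-$ and $E(t)=\frac12\int|u|^2dm$. The control parameter is an analogue of the Rayleigh number,
\begin{equation}\label{Ra}
\Ra=\max_{\psi}\frac{\int w\,\psi^2\rho\,d^2x}{\int\rho^{-1}|\nabla\psi|^2\,d^2x},
\end{equation}
where $\psi=\psi_1(r)\cos\theta$ vanishes on the walls. For given $\rho$ and $n_*$ it is proportional to $N/\Lambda$. Below, ``typically'' means with probability tending to one as $N\to\infty$ at fixed $\delta$, $g$ and $t$.

\emph{Theorem.} There are positive constants $c,C,\varepsilon$, depending only on the trap and on $n_*$, such that the following hold for sufficiently small $\delta>0$.
\begin{enumerate}
\item[(a)] Let $\ln k_N=o(N)$. For each $t$, typically
\begin{equation}\label{plateau}
E_N(k,0)=o(1),\qquad |E_N(k,t)-E(t)|\le Ck^{-2}+o(1)\qquad\text{for all }k\le k_N .
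\end{equation}
Typically, too, no vortex comes within $N^{-30}$ of another, or within $N^{-5}$ of a wall, up to time $t$.
\item[(b)] If $\Ra<1$, then $E(t)\le C\delta^2$ for all $t$.
\item[(c)] If $\Ra>1$, there is a finite-dimensional space of fastest-growing modes, with growth rate $\sigma>0$. Suppose the projection of $g$ on it has norm $\gamma\neq0$. At time $t_\delta=\sigma^{-1}\ln[\varepsilon/(\gamma\delta)]$ we have $E(t_\delta)\ge c$, and typically
\begin{equation}
E_N(C,t_\delta)\ge c .
\end{equation}
Moreover, a fixed finite partition of $D$ then typically has one cell with net charge at least $cN$ and another with net charge at most $-cN$.
\end{enumerate}
The proof is in the Supplemental Material. The constant $c$ does not shrink with the seed, and the seeds with $\gamma=0$ form a proper subspace. Initially the cell charges are only $O(\sqrt N)$. Since $\xi$ is exponentially small in $N$, the vortices stay far outside the range at which they could annihilate.

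The total energy per vortex tends to $\int Vn_0\,dm>0$. By Eq.~(\ref{plateau}), essentially all of it starts at wavenumbers far above the intervortex wavenumber $\sqrt N$. Part (c) therefore moves a fixed fraction of the whole energy across an unbounded range of scales. Because Eq.~(\ref{pde}) conserves $E+\int Vn\,dm$, part (a) also gives the flux law
\begin{equation}\label{flux}
\int_0^t\Pi(k,t')\,dt'\;\longrightarrow\;-E(t)=\int_0^t\!\!\int n\,u\cdot\nabla V\,dm\,dt',
\qquad 1\ll k\le k_N .
\end{equation}
The right side is independent of $k$, and is at most $-c$ at $t=t_\delta$.

The mechanism is convective. Vortices and antivortices precess in opposite directions, so a neutral excess of vortices becomes polarized. The resulting dipolar flow carries the excess toward lower atomic density and releases self-energy. If $w>0$, this flow also draws vortex-rich fluid outward and reinforces the excess. Profiles with $w<0$, including uniform seeding per unit area ($n_*\propto1/\rho$), are always stable.

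For weak inhomogeneity one sets $\rho=1$ everywhere except in $V$, and the threshold can be explicit. Take a disc with atomic density $1-\Delta r^2$ and $n_*=[1+\beta(1-2r^2)]/\pi$, where $0<\beta<1$. Then $\Omega=\Lambda\Delta/(2\pi N)$ and $w=4\beta/(\pi\Omega)$ are constant, and
\begin{equation}
\Ra=\frac{8\beta N}{j_1^2\Lambda\Delta},\qquad
\sigma^2=\max_{q\ge1}\;q^2\Omega^2\Big(\frac{w}{j_q^2}-1\Big),
\end{equation}
where $j_q$ is the first positive zero of the Bessel function $J_q$. Convection begins at $N\simeq1.84\,\Lambda\Delta/\beta$.

In this regime the flow can be made permanent by relaxing the trap. Just after $t_\delta$, ramp $V$ smoothly to $\lambda V$ with $\lambda>0$. The change of $E$ during the ramp is at most a constant times its duration. Afterwards, energy conservation limits any further change to $\lambda(\max V-\min V)$. A short ramp and a small $\lambda$ thus give $E\ge c/2$ forever. Part (a) remains valid, so large-scale flow and macroscopic clusters are typical at every later time.

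The weakly inhomogeneous disc also connects the theorem to a compressible superfluid. Consider the Gross-Pitaevskii equation with Neumann walls,
\begin{equation}\label{gpe}
i\partial_t\Psi=\nabla^2\Psi+\xi^{-2}\big(1+Q/|\ln\xi|-|\Psi|^2\big)\Psi ,
\end{equation}
with $Q=4\pi NV$ outside a thin layer at the wall. Using the vortex motion law of Kurzke, Marzuola and Spirn \cite{KMS}, we show that its solutions with our random vortex data develop the flow and clusters of part (c). Here $\xi\to0$ is taken before $N\to\infty$. In this order of limits the large-scale energy grows from order $N$ to order $N^2$, but it is a vanishing fraction of the total $N|\ln\xi|$.

Earlier evidence for inverse transfer in quantum fluids is numerical or experimental \cite{Neely,Numerics,Simula,Experiments}. The closest proof we know is Nguyen's \cite{Nguyen}, which gives a cutoff-independent transfer in Navier-Stokes flow near a tuned three-vortex collapse. Our theorem concerns typical configurations of arbitrarily many vortices, and its transfer reaches the size of the system. The continuum instability is an analogue of the interchange instability of plasmas \cite{Pair}. Han-Kwan \cite{HanKwan} proved nonlinear stability and instability results for closely related two-species drift equations in a slab. We know of no earlier identification of this instability in a vortex gas. Our analysis uses the energy-Casimir method \cite{Arnold}. The passage to Eq.~(\ref{pde}) is related to M\'enard's limit for vortices of one sign \cite{Menard}, and uses the cancellation of Jabin and Wang \cite{JW}. Recent work treats singular mean-field limits by duality and by likelihood ratios \cite{DJ}.

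We have shown that the trap itself can drive inverse energy transfer and Onsager-type clustering. The transfer in Eq.~(\ref{flux}) goes directly to the largest scales; we do not derive a $k^{-5/3}$ spectrum or a cascade that is local in scale. The constant $c$ is not computed, damping is omitted, and we have not proved that sampling noise alone ($\delta=0$) suffices as a seed. The limit $\Lambda\propto N$ also lies far from present experiments. The size of the effect at moderate $\Lambda$ could be measured by comparing vortices injected near the density maximum with vortices injected uniformly.

\newpage
\begin{center}\textbf{Supplemental Material}\end{center}

\textbf{Kernel estimates and conservation laws.} Constants $c,C$ may change from line to line. Put $y=x-x'$ and
\[
K=\rho(x)^{-1}\nabla_x^\perp G,\qquad K_0(y)=-\frac1{2\pi}\nabla^\perp\ln|y|,\qquad K_1=K-K_0 .
\]
With $K_r$ the radial component at $x$, we have
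\begin{equation}\label{K}
|K|\le\frac C{|y|},\qquad K_1\in L^{5/2}(D\times D),\qquad \int|K_r(x,x')|\,d^2x'\le C\,d(x)^{1/2}.\tag{S1}
\end{equation}
The first is the standard gradient bound for a Green function. For the second, $G+\rho(x')\ln|y|/2\pi$ solves the elliptic equation in $x$ with a source $O(1/|y|)$, which is bounded in $L^{3/2}$. Up to a smooth term, its wall values are those of $\rho(x')\ln\max(|y|,d(x'))/2\pi$. The $W^{1,5/2}$ estimate then gives $\int|K_1|^{5/2}d^2x\le Cd(x')^{-1/2}$, which is integrable in $x'$. The third follows by duality, since bounded vorticity produces a $C^{1/2}$ velocity whose radial component vanishes on the walls.

The fields $u\pm b$ preserve $dm$ and are tangent to the walls. Hence $f_\pm$ keep their upper and lower bounds and stay constant on each wall, and every integral $\int\Phi(f_\pm)\,dm$ is conserved. Solutions are smooth for all time by the usual argument for the Euler equation, based on $\|\nabla u\|_\infty\le C\ln(2+\|\nabla\omega\|_\infty)$. Integration by parts gives
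\[
\frac{dE}{dt}=-\int n\,u\cdot\nabla V\,dm=-\frac d{dt}\int Vn\,dm .
\]

\textbf{Stability below threshold.} Define
\[
\eta=n-n_*,\quad (\varphi,\varphi')=\int\frac{\varphi\varphi'}{w}\,dm,\quad s^2=(\omega,\omega)+(\eta,\eta),\quad T=b\cdot\nabla=\Omega\partial_\theta,\quad B=1-wG .
\]
In this inner product $T$ is antisymmetric and $B$ is symmetric. Both preserve the angular mode number $q$. The quotient in Eq.~(\ref{Ra}), evaluated on mode $q\neq0$, decreases with $|q|$ and is $O(q^{-2})$. Thus the lowest point of the spectrum of $B$ on functions of zero angular mean is $1-\Ra$. Since $u\cdot\nabla n_*=-T(wG\omega)$, Eq.~(\ref{pde}) reads
\begin{equation}\label{lin}
\partial_t\omega+T\eta=-u\cdot\nabla\omega,\qquad
\partial_t\eta+TB\omega=-u\cdot\nabla\eta .\tag{S2}
\end{equation}

\emph{Lemma 1.} Take any sequence of seeds, amplitudes and times for which $s\to0$ and $\delta/s\to0$. Along a subsequence, $\omega/s$ converges weakly in $L^2$ to a function $\hat\omega\ne0$ that has zero angular mean and obeys $(\hat\omega,B\hat\omega)\le0$.

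\emph{Proof.} Choose a smooth $\Phi$ with $\Phi'(n_*/2)=V$ and $c\le\Phi''\le C$. Then $\Phi''(n_*/2)=2/w$. Set
\[
\mathcal C=\sum_\pm\int\big[\Phi(f_\pm)-\Phi(n_*/2)-V(f_\pm-n_*/2)\big]dm\;\ge\;cs^2 .
\]
The difference $\mathcal C-E$ is conserved, so it is $O(\delta^2)=o(s^2)$. Pass to a weakly convergent subsequence. As $G$ is compact, both $E/s^2$ and $\mathcal C/s^2$ tend to $\frac12\int\hat\omega G\hat\omega\,dm$. In particular $\hat\omega\neq0$.

Outside a set of measure $O(s)$ we have $|f_\pm-n_*/2|\le\sqrt s$. There Taylor's formula bounds the integrand of $\mathcal C$, summed over signs, below by $(1-o(1))\,\omega^2/2w$. Deleting the exceptional set does not change the weak limit. Lower semicontinuity gives $\lim\mathcal C/s^2\ge\frac12(\hat\omega,\hat\omega)$, which is $(\hat\omega,B\hat\omega)\le0$.

Finally, $f_+=f_-$ initially, so $\int[\Theta(f_+)-\Theta(f_-)]\,dm=0$ at all times for every smooth $\Theta$. Expanding and dividing by $s$ gives $\int\Theta'(n_*/2)\,\hat\omega\,dm=0$. Since $n_*$ is strictly monotone in $r$, the angular mean of $\hat\omega$ vanishes. $\square$

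If $\Ra<1$, no such $\hat\omega$ exists. As $s$ is continuous in time and initially $O(\delta)$, it follows that $s\le C\delta$ for all time and all small $\delta$. This proves (b). If instead $w<0$, we take $\Phi$ concave. Then $\mathcal C-E\le-c\int(\omega^2+\eta^2)\,dm$, and stability is immediate.

\textbf{Growth above threshold.} On functions of zero angular mean let $S=-TBT$. On mode $q$ it equals $q^2\Omega B\Omega$. This is a compact perturbation of the strictly positive operator $q^2\Omega^2$, and it is positive for large $|q|$. The nonpositive spectrum of $S$ therefore consists of finitely many eigenvalues $-\sigma_j^2$, with real orthonormal eigenfunctions $\phi_j$. These obey
\[
(q^2\Omega^2+\sigma_j^2)\,\phi_j=q^2\Omega\, wG(\Omega\phi_j),
\]
so they are smooth and vanish on the walls. If $\Ra>1$, then $\sigma=\max_j\sigma_j$ is positive. The space in (c) is spanned by the $\phi_j$ with $\sigma_j=\sigma$, and the projection uses $(\cdot,\cdot)$.

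Put $X_j=-(\omega,T^{-1}\phi_j)$ and $Y_j=-(\eta,\phi_j)$. There are $s_0,C>0$, independent of $g$, such that
\begin{equation}\label{slave}
s\le s_0\quad\Longrightarrow\quad s\le C(|X|+\delta).\tag{S3}
\end{equation}
Otherwise Lemma 1 would give a limit for which $\zeta=T^{-1}\hat\omega\ne0$ is orthogonal to every $\phi_j$. Then $(\hat\omega,B\hat\omega)=(\zeta,S\zeta)>0$, a contradiction.

Tested against a smooth function, the right sides of Eq.~(\ref{lin}) are $O(s^2)$ after integration by parts. Using $BT\phi_j=\sigma_j^2T^{-1}\phi_j$, we find
\begin{equation}\label{ode}
\dot X_j=Y_j+O(s^2),\qquad \dot Y_j=\sigma_j^2X_j+O(s^2),\qquad X_j(0)=0,\quad Y_j(0)=-\delta(g,\phi_j).\tag{S4}
\end{equation}
The linear propagator is bounded by $Ce^{\sigma t}$. Choose $\sigma'\in(\sigma/2,\sigma)$ larger than every $\sigma_j<\sigma$, and set $P(t)=\delta(\gamma e^{\sigma t}+e^{\sigma't})$. The solution of the linear part of Eq.~(\ref{ode}) is bounded by $C_0P$.

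Suppose that $s\le s_0$ and $|(X,Y)|\le2C_0P$ up to time $t$. Then Eq.~(\ref{slave}) gives $s\le CP$. Since $2\sigma'>\sigma$, the deviation from the linear solution is at most
\[
C\int_0^te^{\sigma(t-t')}P(t')^2dt'\le CP(t)^2 .
\]
For a small fixed $\varepsilon$, both assumptions are thus strictly improved while $P\le2\varepsilon$, and by continuity they hold throughout that time. Now $P(t_\delta)\to\varepsilon$ as $\delta\to0$. Hence, for small $\varepsilon$ and then small $\delta$,
\[
|X(t_\delta)|\ge\frac{\gamma\delta}{\sigma}\sinh\sigma t_\delta-C\varepsilon^2\ge\frac{\varepsilon}{4\sigma}.
\]
Each $X_j$ is the integral of $\omega$ against a smooth function that vanishes on the walls, so $|X|^2\le CE$. Therefore $E(t_\delta)\ge c$, with $c$ independent of $\delta$ and $g$.

\textbf{Random vortices and the continuum flow.} Write $z=(x,\kappa)$ and $f(t,z)=f_\kappa(t,x)$. Let $\langle\cdot\rangle_t$ denote the average over $N$ independent samples from $f(t)$, and let $\mathbb E$ denote the average over the true dynamics. Fix a final time $t_*$. In this section and the next, constants may depend on $f$ and $t_*$.

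\emph{Lemma 2.} For $t\le t_*$, events whose probability tends to zero under $\langle\cdot\rangle_t$ also have probability tending to zero for the true configuration at time $t$. The separation bounds in (a) hold.

\emph{Proof.} Let $d_i=d(x_i)$. The term $K_0$ does not change the distance within a pair. For $d_0<1/2$, Eq.~(\ref{K}) and H\"older's inequality therefore give
\begin{equation}\label{sep}
\Big\langle\Big|\frac d{dt}\sum_id_i^{-1/4}\Big|\Big\rangle_t\le CN,\qquad
\Big\langle\mathbf 1_{\min d_i\ge d_0}\Big|\frac d{dt}\sum_{i\ne j}|x_i-x_j|^{-1/10}\Big|\Big\rangle_t\le CN^2|\ln d_0| .\tag{S5}
\end{equation}
The same bounds hold for the measure $m^{\otimes N}$, which the dynamics preserves. As in Ref.~\cite{DP}, they show that almost every trajectory exists for all time.

By Liouville's theorem, the true probability density along a trajectory equals $e^{L(t)}\prod_if(t,z_i(t))$, where
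\[
L(t)=\sum_i\big[\ln f(0,z_i(0))-\ln f(t,z_i(t))\big].
\]
It suffices to show that $\sup_tL$ is bounded above in probability. Fix $A\ge1$. Let $t_A$ be the first time at which $L\ge2A$ or $\min d_i\le N^{-5}$, and let $t_A=t_*$ if there is none. For any function $W\ge0$ of the configuration,
\begin{equation}\label{transfer}
\mathbb E\big[W(t)\,\mathbf 1_{t\le t_A}\big]\le e^{2A}\langle W\rangle_t .\tag{S6}
\end{equation}
Equations (\ref{sep}) and (\ref{transfer}) and Markov's inequality show that the separation bounds hold up to $t_A$ with probability $1-o(1)$. In particular, stopping at a wall has probability $o(1)$.

For a kernel $h(z,z')$, let $h^\circ$ be obtained by removing its $f(t)$-mean in each argument. Set $U[h]=N^{-1}\sum_{i\ne j}h^\circ(z_i,z_j)$. Then
\begin{equation}\label{U}
\langle U[h]^2\rangle_t\le C\|h\|_2^2,\qquad \langle|U[h]|\rangle_t\le CN\|h\|_1 .\tag{S7}
\end{equation}
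With $\tilde K(x,z')=\kappa'K(x,x')-u(x)$ and $b_R=\rho^{-1}\nabla^\perp R$, the velocity of vortex $i$ exceeds its continuum value by
\begin{equation}\label{v}
v_i=\frac1N\sum_{j\ne i}\tilde K(x_i,z_j)+\frac{\kappa_ib_R(x_i)-u(x_i)}N ,\tag{S8}
\end{equation}
and $\dot L=-\sum_iv_i\cdot\nabla\ln f(z_i)$. The last term of Eq.~(\ref{v}) contributes a bounded amount, because $b_R$ is azimuthal and $\partial_\theta f=O(d)$. The kernel $\tilde K\cdot\nabla\ln f$ has mean zero in $z'$ by definition. It has mean zero in $z$ because $\rho\tilde K$ is divergence free and tangent to the walls.

Now add the two orderings of each pair. Since $K_0$ is odd, its singularity cancels for equal signs. We obtain
\[
\dot L=U[h_0]+U[h]+O(1),\qquad \|h_0\|_2\le C,
\]
where $h=\nabla\ln(f_+f_-)(t,x)\cdot K_0(y)$ if $(\kappa,\kappa')=(+,-)$, and $h=0$ otherwise.

Put $\ell_0=e^{-120A}$. Split $h$ smoothly into a far part, supported in $|y|\ge\ell_0$, and pieces $h_\ell$ supported in $\ell/2\le|y|\le2\ell$, for $\ell=\ell_0,\ell_0/2,\dots$. Let $h_{\rm f}$ be the sum of $h_0$ and the far part. Then $\|h_{\rm f}\|_2^2\le CA$. By Schur's test its norm as an integral operator is at most $C$, independently of $A$.

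For a fixed square-integrable kernel, $U$ converges in law as $N\to\infty$ to $Z=\sum_l\lambda_l(g_l^2-1)$ \cite{Serfling}. Here the $g_l$ are independent standard Gaussians, and the $\lambda_l$ are the eigenvalues of the symmetrized, centered kernel. For $h_{\rm f}$ and a small constant $a>0$, the mean of $e^{aZ}$ is at most $\exp(2a^2\sum\lambda_l^2)\le e^{CA}$. Equation (\ref{U}) supplies uniform integrability. So there is a $C_1$, independent of $A$, with
\begin{equation}\label{far}
\limsup_{N\to\infty}\big\langle(U[h_{\rm f}]-C_1A)_+\big\rangle_t\le e^{-3A}.\tag{S9}
\end{equation}
By Eq.~(\ref{U}), the pieces with $\ell<N^{-2}$ together have mean absolute value $O(1/N)$. For each of the $O(\ln N)$ remaining pieces, the next section proves
\begin{equation}\label{near}
\mathbb E\sup_{t\le t_A}\Big|\int_0^tU[h_\ell]\,dt'\Big|\le Ce^{2A}\big(\ell^{1/40}+N^{-1/4}\big).\tag{S10}
\end{equation}
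These bounds sum to $Ce^{-A}+o(1)$. Combine them with Eqs.~(\ref{transfer}) and (\ref{far}). With probability at least $1-Ce^{-A}-o(1)$,
\[
L(t)-L(t')\le(C_1A+C)(t-t')+3\qquad\text{for all }t'\le t\le t_A .
\]
For large $A$, the passage of $L$ from $A$ to $2A$ then takes time at least $1/(2C_1)$. Apply this to $A=2^jA_0$ for $0\le j\le J=\lceil2C_1t_*\rceil$. We get $\sup_{t\le t_*}L\le2^{J+1}A_0$ with probability at least $1-Ce^{-A_0}-o(1)$. Since $A_0$ is arbitrary, the lemma follows. $\square$

\textbf{Close vortex-antivortex encounters.} It remains to prove Eq.~(\ref{near}). The point is that the opposite drifts $\pm b$ quickly pull a close pair apart. Regard $h_\ell$ as a function of $(t,x,y)$, put $\tau=\ell^{19/20}$, and define
\[
\chi=\int_0^\tau\Big(1-\frac p\tau\Big)h_\ell\big(t,x,y+2pb(x)\big)\,dp,\qquad
\bar h=\frac1\tau\int_0^\tau h_\ell\big(t,x,y+2pb(x)\big)\,dp .
\]
Then $2b\cdot\nabla_y\chi=\bar h-h_\ell$. Both functions vanish for $|y|>C\tau$. With $\nabla_x$ taken at fixed $y$,
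\[
|\chi|\le C\tau/\ell,\qquad |\nabla_y\chi|\le C\tau/\ell^2,\qquad |\partial_t\chi|+|\nabla_x\chi|\le C\tau^2/\ell^2 .
\]
In particular $\|\chi\|_2\le C\ell^{9/10}$. Also $|\bar h|\le C/(\tau|b|)$ and $\int|\bar h|\,d^2y\le C\ell$. Since $1/|b|=1/(\Omega r)$ is integrable, $\|\bar h\|_2\le C\ell^{1/40}$.

Along the continuum flow the relative velocity of the pair is $2b(x)+O(|y|)$. The derivative of $\chi$ along that flow is therefore $\bar h-h_\ell$, up to an error of $L^2$ norm $C\tau^3/\ell^2=C\ell^{17/20}$. This derivative commutes with centering, because the same flow transports $f$. Along the true dynamics we thus have
\begin{equation}\label{corr}
\frac d{dt}U[\chi]=-U[h_\ell]+U[h']+\mathcal R,\qquad \|h'\|_2\le C\ell^{1/40},\qquad
\mathcal R=\frac1N\sum_{i\ne j}\Xi(z_i,z_j)\cdot v_i .\tag{S11}
\end{equation}
Here $\Xi$ is the gradient of $\chi^\circ(z,z')+\chi^\circ(z',z)$ in $x$ at fixed $x'$. It has mean zero in $z'$ and satisfies
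\[
|\Xi|\le C\tau\ell^{-2}\big(\mathbf 1_{|y|\le C\tau}+\tau^2\big),\qquad \sup_z\|\Xi(z,\cdot)\|_2\le C\ell^{-1/10}\le CN^{1/5}.
\]
In the $(i,j)$ term of $\mathcal R$ write
\[
Nv_i=\kappa_jK(x_i,x_j)+\big[\kappa_ib_R(x_i)-2u(x_i)\big]+\sum_{k\ne i,j}\tilde K(x_i,z_k).
\]
We bound the mean absolute value of the three contributions under $\langle\cdot\rangle_t$.
\begin{enumerate}
\item[i)] \emph{Mutual advection.} The term $K_0$ gives a vortex and an antivortex the same velocity. It therefore acts on $\chi$ only through $\nabla_x$ at fixed $y$, and contributes $C\tau^3/\ell^2$. The centering terms obey the same bound. By H\"older's inequality, $K_1$ contributes $C\tau\ell^{-2}\tau^{6/5}=C\ell^{9/100}$.
\item[ii)] \emph{One-body terms.} Before $t_A$ we may restrict $b_R$ to $d\ge N^{-5}$, where its $L^1$ norm is $O(\ln N)$. Given $z_i$, the sum over $j$ has independent centered terms. The contribution is at most $CN^{-1/2}\ell^{-1/10}\ln N$.
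\item[iii)] \emph{Third vortices.} The part of $K$ with $|x_i-x_k|<N^{-2}$, centered in $z_k$, contributes $O(1/N)$ by its $L^1$ norm. The remaining three-body kernel is centered in $z_j$ and $z_k$, and has $L^2$ norm at most $C\ell^{-1/10}\sqrt{\ln N}$. After its mean in $z_i$ is removed, terms with different index sets are orthogonal. They contribute $CN^{-1/2}\ell^{-1/10}\sqrt{\ln N}$. The removed mean is a centered two-body kernel bounded by $C\tau^3\ell^{-2}/(\tau+|x_j-x_k|)$. By Eq.~(\ref{U}) it contributes at most $C\ell^{1/2}$.
\end{enumerate}
The last two terms of the identity in Eq.~(\ref{corr}) therefore have mean absolute value at most $C(\ell^{1/40}+N^{-1/4})$.

To control the supremum in time, take a grid of spacing $\ell^{1/2}$ and integrate Eq.~(\ref{corr}) up to the last grid point before $t$. By Eqs.~(\ref{transfer}) and (\ref{U}), the sum of $|U[\chi]|$ over grid points up to $t_A$ has expectation at most $Ce^{2A}\ell^{2/5}$. The integral over the leftover interval is at most $\ell^{1/4}(\int_0^{t_A}U[h_\ell]^2dt)^{1/2}$. Its expectation is at most $Ce^A\ell^{1/4}$, since $\|h_\ell\|_2\le C$. This proves Eq.~(\ref{near}). All estimates are unchanged if $V$ is multiplied by a smooth positive function of time, as in the ramp of the main text.

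\textbf{Spectrum and clusters.} Let $\omega_l=\int\omega e_l\,dm$. Then $E=\frac12\sum_l\omega_l^2$ and $\sum_lk_l^2\omega_l^2=\int\rho^3\omega^2d^2x\le C$. The continuum energy above $k$ is thus at most $C/k^2$, uniformly in $t$ and $\delta$. Since $\int\rho^{-1}e_l^2\,d^2x=k_l^{-2}$, Weyl's law gives
\[
\Big\langle\sum_{k_l\le k_N}\Big[\frac1N\sum_i\kappa_ie_l(x_i)-\omega_l\Big]^2\Big\rangle_t
\le\frac CN\sum_{k_l\le k_N}k_l^{-2}\le\frac{C\ln(2+k_N)}N\longrightarrow0 .
\]
Lemma 2 transfers this convergence in probability to the true dynamics and proves (a). Together with $E(t_\delta)\ge c$, it gives the energy bound in (c), after adjusting the constants.

For the clusters, note that $2E=\int\omega\,G\omega\,dm$, and that $\omega$, $G\omega$ and $\nabla G\omega$ are uniformly bounded. For a partition into cells $D_a$ of diameter at most $\ell$,
\[
2E\le C\sum_a\Big|\int_{D_a}\omega\,dm\Big|+C\ell .
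\]
When $E\ge c$, a small fixed $\ell$ bounds the sum below. The cell integrals add to zero, so one is at least $c'>0$ and another is at most $-c'$. The law of large numbers and Lemma 2 give the cell charges in (c). This completes the proof of the theorem.

\textbf{Gross-Pitaevskii limit.} Let $D$ be the unit disc, and let $Q$ be smooth with $\nabla Q$ compactly supported in $D$. Write a solution of Eq.~(\ref{gpe}) as $\Psi=\Psi_0\varphi$, where $\Psi_0$ is the ground state. Call a family $\varphi$ well prepared for $(x_i,\kappa_i)$ if two conditions hold as $\xi\to0$. First, the vorticity $\det\nabla\varphi$ tends to $\pi\sum_i\kappa_i\delta_{x_i}$ in the dual of the Lipschitz functions that vanish on the wall. Second, the energy above the ground state is $N(\pi|\ln\xi|+\gamma_0)+H_0+o(1)$. Here $\gamma_0$ is the core constant and
\[
H_0=\pi\sum_iQ(x_i)+\pi\sum_i\ln(1-|x_i|^2)+4\pi^2\sum_{i<j}\kappa_i\kappa_jG(x_i,x_j),
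\]
with $\rho=1$ in $G$. Theorem 1 of Ref.~\cite{KMS} states that, for such data, the vorticity converges on a time interval independent of $\xi$ to point vortices obeying $\pi\kappa_i\dot x_i=\nabla_i^\perp H_0$. For $Q=4\pi NV$ this is Eq.~(\ref{H}) with $\rho=1$ and $R=\ln(1-r^2)/4\pi$, after a rescaling of time.

We flatten $Q$ within $N^{-5}$ of the wall, so that $\nabla Q$ has compact support. By (a), this typically leaves the trajectories unchanged up to $t_\delta$. Fix such a trajectory and any well-prepared initial family. Consider the set of $t\in[0,t_\delta]$ for which there are times $t_\xi\to t$ with $\varphi(t_\xi)$ well prepared for $x_i(t)$. This set contains 0, and it is closed by a diagonal argument. The cited theorem, together with conservation of the Gross-Pitaevskii energy and of $H_0$, extends it to the right of each of its points below $t_\delta$. It therefore contains $t_\delta$.

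At the corresponding times the Gross-Pitaevskii vorticity converges to the configuration described in (c). The modes $e_l$ are admissible test functions, so the energy below any fixed wavenumber, computed from this vorticity, converges as well.

\end{document}
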